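\documentclass[conference]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{\textbf{Theorem}}
\newtheorem{lemma}{\textbf{Lemma}}
\newtheorem{proposition}{\textbf{Proposition}}
\theoremstyle{definition}
\newtheorem{example}{\textbf{Example}}
\newcommand{\Rr}{\mathscr{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Xh}{\hat X}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}
\title{The Zhang--Berger Region for Multiple Descriptions Is Not Tight, and Its Worst-Case Loss Is 3/2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that the Zhang--Berger inner bound is not the rate--distortion region of the two-description problem. The rates it requires can exceed the optimal ones by a factor arbitrarily close to $3/2$, and by no larger factor. The same holds for its $k$-letter extension for every fixed $k$. The proof uses sources whose central reproduction has two deterministic components, for which the optimization over the auxiliary random variable essentially reduces to a few extreme choices. Strict suboptimality is also proved for a uniform ternary source.
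\end{abstract}

\section{Introduction}
A {\em two-description problem} consists of a discrete memoryless source $(\Xc,p(x))$ and three distortion measures $d_j\colon \Xc\times\hat\Xc_j\to[0,\infty)$, $j=0,1,2$, on finite alphabets. The encoder maps $X^n$ to descriptions $M_1\in[1:2^{nR_1}]$ and $M_2\in[1:2^{nR_2}]$. Side decoder $j\in\{1,2\}$ computes $\Xh_j^n$ from $M_j$, and the central decoder computes $\Xh_0^n$ from $(M_1,M_2)$.

We say that the problem has {\em two deterministic components} if $\hat\Xc_0$ is the edge set $\Gamma\subseteq\hat\Xc_1\times\hat\Xc_2$ of a bipartite graph and
\[
d_0(x,e)=\max\{d_1(x,f_1(e)),\,d_2(x,f_2(e))\},
\]
where $f_1(e)$ and $f_2(e)$ are the left and right endpoints of $e$. Our main construction is of this kind.

\begin{example}[Hyperplane source]\label{ex:hyper}
Let $\Pc$ be the point set of the $m$-dimensional projective space over the field with $q=2^\ell$ elements. The source symbol $X=(X_1,X_2)$ is a pair of independent, uniformly distributed hyperplanes. Side decoder $j$ has to name a point of $X_j$, that is, $\hat\Xc_j=\Pc$ and $d_j(x,a)=1\{a\notin x_j\}$. The central decoder has to name an edge $(u,v)$ of a given graph $\Gamma\subseteq\Pc\times\Pc$ with $u\in X_1$ and $v\in X_2$.
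\end{example}

For a distortion triple $D=(D_0,D_1,D_2)$, let $\Rr(D)$ be the closure of the set of rate pairs achievable under expected distortion constraints~\cite[Ch.~13]{NIT}. The {\em Zhang--Berger region} $\Rr_1(D)$ is the closure of the set of pairs satisfying
\begin{align}
\begin{split}\label{zb}
R_j&\ge I(X;W,\Xh_j),\quad j=1,2,\\
R_1+R_2&\ge I(X;W,\Xh_0,\Xh_1,\Xh_2)\\
&\qquad+I(X;W)+I(\Xh_1;\Xh_2|W)
\end{split}
\end{align}
for some $p(w,\hat x_0,\hat x_1,\hat x_2|x)$ with $W$ finite and $\E d_j(X,\Xh_j)\le D_j$, $j=0,1,2$. It is known that $\Rr_1(D)\subseteq\Rr(D)$~\cite{ZB,VKG}. The form~\eqref{zb} is from~\cite{VKG} and is equivalent to the original one~\cite{Wang}. Applying~\eqref{zb} to the source $X^k$ with averaged distortions and dividing the rates by $k$ gives the $k$-letter region $\Rr_k(D)$, and $\Rr_1(D)\subseteq\Rr_k(D)\subseteq\Rr(D)$.

With $W$ used only for time sharing, \eqref{zb} is the region of El Gamal and Cover~\cite{EGC}. That region is optimal for the quadratic Gaussian problem~\cite{Ozarow}, when there is no excess sum rate~\cite{Ahlswede}, and when one side decoder losslessly recovers a function of the source~\cite{FuYeung}. Zhang and Berger~\cite{ZB} showed in 1987 that a common description $W$ can strictly enlarge it. For three or more descriptions, further gains come from richer message sharing~\cite{CMS} and from coset codes~\cite{Shirani}. For two descriptions, it has to our knowledge remained open whether~\eqref{zb} is optimal.

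Several other inner bounds have been disproved through their multi-letter extensions, including the Han--Kobayashi region~\cite{NXY} and, recently, Marton's region~\cite{HLL}. The difficult step in such an argument is to optimize over all auxiliary random variables in the single-letter region.

We show that the Zhang--Berger region is not optimal and find its exact worst-case loss. The outcome of the optimization resembles a result of Kim and El Gamal~\cite{KEG}. They considered broadcast channels built from two functions $f_1,f_2$ of the input, and proved that on each supporting hyperplane the auxiliary random variables can be taken to be $f_1$, $f_2$, the input, or a constant. Here the central reproduction plays the role of the input. When $\Xh_j=f_j(\Xh_0)$, the choices $W=f_1$, $W=f_2$, and $W=\emptyset$ turn the last two terms of~\eqref{zb} into $I(X;f_1)$, $I(X;f_2)$, and $I(f_1;f_2)$. We design $\Gamma$ so that no $W$ does appreciably better than these. The penalty is then about $\ell$ bits for every source symbol, whereas a code that uses one edge for a whole block pays for the dependence between its endpoints only once.

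The result has the following consequences:
\begin{itemize}
\item Neither the Zhang--Berger region nor any fixed-letter extension of it is the rate--distortion region in general.
\item These regions are not within a constant number of bits of optimal. Their worst-case factor is that of simply repeating one description inside the other.
\item The optimality result of~\cite{Ahlswede} is not stable over alphabets. The optimal excess rate can tend to zero while that of~\eqref{zb} tends to infinity.
\end{itemize}
A separate argument shows that the region already fails for ternary alphabets (see Example~\ref{ex:ternary} in Section~\ref{sec:main}).

\section{Worst-Case Loss of the Zhang--Berger Region}\label{sec:main}
Rates are in bits unless stated otherwise. Our main result is the following.
\begin{theorem}\label{thm}
\textnormal{(a) For every two-description problem and every $D$, if $(R_1,R_2)\in\Rr(D)$, then $\frac32(R_1,R_2)\in\Rr_1(D)$.}

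\textnormal{(b) For every $k\ge1$ and $c<3/2$, there exist a two-description problem, a triple $D$, and a pair $(R_1,R_2)\in\Rr(D)$ such that $c(R_1,R_2)\notin\Rr_k(D)$.}
\end{theorem}

Part (a) needs only standard steps. Take a sequence of codes and the joint pmf of $(X,\Xh_0,\Xh_1,\Xh_2)$ at a uniformly chosen time. Since the source is memoryless, any limit point of these pmfs meets the distortion constraints and satisfies
\[
R_j\ge I(X;\Xh_j),\qquad R_1+R_2\ge I(X;\Xh_0,\Xh_1,\Xh_2)
\]
for $j=1,2$. Setting $W=\Xh_1$ in~\eqref{zb} shows that $(R_1,R_1+R_2)\in\Rr_1(D)$, and setting $W=\Xh_2$ shows that $(R_1+R_2,R_2)\in\Rr_1(D)$. The region is convex because $W$ can include a time-sharing variable. For $(R_1,R_2)\ne(0,0)$, mixing these two points with weights proportional to $R_2^2$ and $R_1^2$ gives
\[
\Big(1+\frac{R_1R_2}{R_1^2+R_2^2}\Big)(R_1,R_2)\in\Rr_1(D),
\]
and the factor in front is at most $3/2$.

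For part (b), fix $k$ and consider Example~\ref{ex:hyper} with
\[
n=\ell^2,\quad m=n+k,\quad M=q^k,\quad \Delta=m\ell+6.
\]
The numbers of points and of hyperplanes both equal $N=1+q+\dots+q^m$, and $\log N\le m\ell+1$. We use the following graph, whose existence is shown in Appendix~\ref{app:graph}.

\begin{lemma}\label{lem:graph}
\textnormal{For all sufficiently large $\ell$, there exists $\Gamma\subseteq\Pc\times\Pc$ with two properties.}

\textnormal{(P1) If $A,B\subseteq\Pc$ and $\min\{|A|,|B|\}\le M$, then $|\Gamma\cap(A\times B)|\le\Delta(|A|+|B|)$.}

\textnormal{(P2) For every source sequence $x^n$, there is an edge $(u,v)\in\Gamma$ such that $u\in x_{1i}$ and $v\in x_{2i}$ for all $i\in[1:n]$.}
\end{lemma}

With this graph, both regions can be described explicitly up to lower-order terms.

\begin{proposition}\label{prop}
\textnormal{For the hyperplane source with the graph of Lemma~\ref{lem:graph}:}

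\textnormal{(i) $\Rr(0,0,0)$ contains all pairs with $R_1,R_2\ge\ell+(k+1)/\ell$, and only pairs with $R_1,R_2\ge\ell$.}

\textnormal{(ii) For every $D$, each pair in $\Rr_k(D)$ satisfies
\[
R_1+R_2\ge3\ell(1-D_0-D_1-D_2)-5\log(10\Delta)-1.
\]}
\end{proposition}

For achievability in (i), the encoder finds the edge $(u,v)$ in (P2) and sends $M_1=u$ and $M_2=v$. At all $n$ times, the side decoders output $u$ and $v$, and the central decoder outputs $(u,v)$. All distortions are zero, and each rate is at most $(m\ell+1)/n\le\ell+(k+1)/\ell$. The lower bounds are proved in Section~\ref{sec:lower}. Since $\Delta=O(\ell^3)$, letting $\ell\to\infty$ with $D=(0,0,0)$ gives Theorem~\ref{thm}(b).
\smallskip

\noindent{\bf Example 1 (continued).}
At zero distortion, the true region is, to within $o(1)$, the quadrant with corner $(\ell,\ell)$. By Proposition~\ref{prop} and the proof of Theorem~\ref{thm}(a), the region $\Rr_k$ is, to within $O(\log\ell)$,
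\[
\{(R_1,R_2)\colon R_1\ge\ell,\ R_2\ge\ell,\ R_1+R_2\ge3\ell\}.
\]
Its corners $(\ell,2\ell)$ and $(2\ell,\ell)$ correspond to $W=f_1(\Xh_0)$ and $W=f_2(\Xh_0)$. The central decoder alone requires rate at least $2\ell$ (Lemma~\ref{lem:inc} below). Hence the optimal excess rate is at most $2(k+1)/\ell$, while that of $\Rr_k$ is $\ell-O(\log\ell)$. The gap persists for every fixed $D$ with $D_0+D_1+D_2<1/3$.
\smallskip

The alphabets above are large. The next example has a small gap, but it uses only three symbols and two letters.

\begin{example}[Ternary source]\label{ex:ternary}
In this example we use nats. Let $X$ be uniform on $\mathbb Z_3$, and let all reproduction alphabets be $\mathbb Z_3$. Let $d_0$ be the Hamming distortion with $D_0=0$, and let $d_1=d_2=d$, where
\[
d(x,x)=0,\quad d(x,x+1)=1,\quad d(x,x+2)=100.
\]
For $\eps>0$, put $\kappa=(1+e^{-4\eps}+e^{-\eps})/3$ and
\[
D_1=e^{-4\eps}/(3\kappa),\qquad D_2=e^{-\eps}/(3\kappa).
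\]
We prove that {\em for all sufficiently small $\eps$, the minimum sum rate of $\Rr_2(D)$ is strictly smaller than that of $\Rr_1(D)$}.

Write $U=\Xh_1$ and $V=\Xh_2$. The sum bound in~\eqref{zb} is never below the sum of the two individual bounds. So the minimum sum rate of $\Rr_1(D)$ is $\ln3$ plus the infimum of
\begin{equation}\label{excess}
I(X;W)+I(U;V|W).
\end{equation}

Let $g(u,v)$ be the unique $x$ for which $(u-x,v-x)$ is $(0,0)$, $(1,0)$, or $(0,1)$, and let $t(u,v)$ be $0$, $4$, or $1$ in these three cases. Define the pmf $p^*$ by
\[
p^*(u,v)=e^{-\eps t(u,v)}/(9\kappa),\qquad X=g(U,V).
\]
Under $p^*$, each of $X,U,V$ is uniform and independent of $U-V$, the side distortions are $D_1$ and $D_2$, and $I(U;V)$ equals
\[
I^*=-\ln\kappa-\eps(4D_1+D_2).
\]
The next lemma gives a supporting hyperplane at this point. Its proof is in Appendix~\ref{app:ternary}.

\begin{lemma}\label{lem:ternary}
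\textnormal{For all sufficiently small $\eps>0$, every pmf of $(X,U,V)$ on $\mathbb Z_3^3$ satisfies
\begin{align*}
\Phi:={}&\ln3-H(X)+I(U;V)\\
&+\eps\,\E[4d(X,U)+d(X,V)]+\ln\kappa\ \ge\ 0.
\end{align*}}
\end{lemma}

Applying the lemma given $W=w$ and averaging over $w$ shows that~\eqref{excess} is at least $I^*$. Thus $W=\emptyset$ is optimal for one letter.

Now let $(\mathbf X,\mathbf U,\mathbf V)$ consist of two independent copies $(X_i,U_i,V_i)$ of $p^*$. We perturb this product pmf, as in the local tensorization tests of~\cite{Nair}. With $\omega=e^{2\pi\mathrm i/3}$ and expectations under $p^*$, define
\begin{align}
\begin{split}\label{coeff}
r&=\E\,\omega^{U-V}=\tfrac{\eps}{6}(5-3\sqrt3\,\mathrm i)+O(\eps^2),\\
\alpha_1&=\E\,\omega^{X-U}=(2+\bar\omega)/3+O(\eps),\\
\alpha_2&=\E\,\omega^{X-V}=(2+\bar\omega)/3+O(\eps).
\end{split}
\end{align}
Put $\sigma=\bar\alpha_1^{-2}$, $\tau=\bar\alpha_2^{-2}$, and
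\[
\Psi=\sigma\omega^{U_1+U_2}-\tau\omega^{V_1+V_2}.
\]
Then $\E(\Psi|\mathbf X)=0$ and
\begin{align*}
\E|\Psi|^2&=|\sigma|^2+|\tau|^2-2\re(\sigma\bar\tau r^2),\\
\E(\Psi|\mathbf U)&=(\sigma-\tau\bar r^2)\,\omega^{U_1+U_2},\\
\E(\Psi|\mathbf V)&=(\sigma r^2-\tau)\,\omega^{V_1+V_2}.
\end{align*}
For small $\delta>0$, let $W\in\{-1,1\}$ have conditional pmf $(1+w\delta\re\Psi)/2$ given $(\mathbf U,\mathbf V)$. This does not affect the distortions. For $T$ equal to $\mathbf X$, $\mathbf U$, $\mathbf V$, or $(\mathbf U,\mathbf V)$,
\begin{align*}
I(W;T)&=\tfrac{\delta^2}{2}\E\big[(\re\E(\Psi|T))^2\big]+O(\delta^4)\\
&=\tfrac{\delta^2}{4}\E|\E(\Psi|T)|^2+O(\delta^4).
\end{align*}
The second equality holds because adding $1$ to each of $X_1,U_1,V_1$ preserves the pmf and multiplies $\E(\Psi|T)$ by $\omega$, so that $\E[\E(\Psi|T)^2]=0$. Consequently,
\begin{align*}
&I(\mathbf X;W)+I(\mathbf U;\mathbf V|W)-2I^*\\
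&=I(W;\mathbf X)+I(W;\mathbf U,\mathbf V)-I(W;\mathbf U)-I(W;\mathbf V)\\
&=\tfrac{\delta^2}{4}\big[2\re(\sigma\bar\tau r^2)-|r|^4(|\sigma|^2+|\tau|^2)\big]+O(\delta^4).
\end{align*}
By~\eqref{coeff}, $\sigma\bar\tau=9+O(\eps)$ and $\re(r^2)=-\eps^2/18+O(\eps^3)$. The bracket is therefore $-\eps^2+O(\eps^3)$. Taking first $\eps$ and then $\delta$ small gives a sum rate in $\Rr_2(D)$ below $\ln3+I^*$.
\end{example}

\section{Proof of the Lower Bounds}\label{sec:lower}
We return to Proposition~\ref{prop}. A source block consists of independent hyperplanes $X_{ji}$, where $j\in\{1,2\}$ and $i$ is the time index. Call a triple $(j,i,a)$ an {\em incidence} if $a\in X_{ji}$.

\begin{lemma}\label{lem:inc}
\textnormal{Let $\mathbf X$ be a source block of any length. Suppose that a random variable $T$ determines a set $S(T)$ of triples, at most two for each $(j,i)$, which are almost surely all incidences. Then $I(\mathbf X;T)\ge\ell\,\E|S(T)|$.}
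\end{lemma}
\begin{proof}
For $s\in\{1,2\}$, a uniform hyperplane contains $s$ given distinct points with probability $(q^{m+1-s}-1)/(q^{m+1}-1)\le q^{-s}$. So given $T=t$, the block lies in a set of prior probability at most $q^{-|S(t)|}$. The relative entropy of its conditional pmf with respect to its prior is then at least $\ell|S(t)|$. Now average over $t$.
\end{proof}

For a single letter and $T=\Xh_j$ at zero distortion, the lemma gives $I(X;\Xh_j)\ge\ell$ for $j=1,2$ and $I(X;\Xh_0)\ge2\ell$. By the converse to the rate--distortion theorem, this completes part (i).

The main step for part (ii) is a bound that holds for every $W$. It uses the known principle that the mutual information between the endpoints of an edge is hard to extract when the graph has no small dense subgraphs; see~\cite{GK} for the notion of extraction and~\cite{CMRSV} for constructions of this type.

\begin{lemma}\label{lem:main}
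\textnormal{Let $W$ and $U^k,V^k\in\Pc^k$ be arbitrarily jointly distributed with $X^k$, and let
\[
J=\{i\colon (U_i,V_i)\in\Gamma,\ U_i\in X_{1i},\ V_i\in X_{2i}\}.
\]
Then
\[
I(X^k;W)+I(U^k;V^k|W)\ge\ell\,\E|J|-5k\log(10\Delta).
\]}
\end{lemma}
\begin{proof}
For each value $w$ and each $i$, define
\begin{align*}
A_{wi}&=\{u\colon \Prob(U_i=u|W=w)>1/M\},\\
B_{wi}&=\{v\colon \Prob(V_i=v|W=w)>1/M\}.
\end{align*}
Both sets have fewer than $M$ elements. Call an edge $(u,v)$ {\em heavy} for $(w,i)$ if $u\in A_{wi}$ or $v\in B_{wi}$, and {\em light} otherwise. We treat the two kinds separately.
\begin{itemize}
\item {\em Heavy edges.} For any $A,B\subseteq\Pc$, apply (P1) to $(A\cap A_{wi},B)$ and to $(A,B\cap B_{wi})$. This shows that $A\times B$ contains at most $2\Delta(|A|+|B|)$ heavy edges. Hence every nonempty induced subgraph of the bipartite graph of heavy edges has a vertex of degree at most $4\Delta$. Remove such vertices one at a time, directing the remaining edges of each away from it. This orients the heavy edges with all out-degrees at most $4\Delta$. Number the outgoing edges at each vertex.

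\item {\em Light edges.} The vector with entries $M\Prob(U_i=u|W=w)1\{u\notin A_{wi}\}$ lies in $[0,1]^{\Pc}$ and has sum at most $M$. It is therefore a convex combination of indicators of sets of size at most $M$. The same is true for $V_i$. By (P1), the light edges have probability at most $\Delta\cdot2M/M^2$ under $p(u_i|w)p(v_i|w)$. Let $L_w$ be the set of pairs $(u^k,v^k)$ such that $(u_i,v_i)$ is a light edge for $(w,i)$ for some $i$. Then
\begin{equation}\label{light}
\sum_{(u^k,v^k)\in L_w}p(u^k|w)\,p(v^k|w)\le\frac{2k\Delta}{M}.
\end{equation}
\end{itemize}

Define a label $C=(C_1,\dots,C_k)$ as follows. If $i\notin J$, set $C_i=0$. If $i\in J$ and $(U_i,V_i)$ is light for $(W,i)$, set $C_i=*$. Otherwise, let $C_i$ record the side on which the tail of the edge lies and the number of the edge at its tail. Each $C_i$ takes at most $8\Delta+2$ values, so $H(C)\le k\log(10\Delta)$.

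Let $\Theta=1$ if some $C_i=*$, and $\Theta=0$ otherwise. Let $Z$ be the list of the heads of the edges $(U_i,V_i)$, $i\in J$, if $\Theta=0$, and the empty list if $\Theta=1$. Fix $(w,c)$ of positive probability.
\begin{itemize}
\item Suppose that $c$ contains no $*$. Given $(w,c)$, either endpoint of each listed edge determines its head. So $Z$ is a function of $U^k$ and also of $V^k$, and
\[
I(U^k;V^k|w,c)\ge H(Z|w,c).
\]
In effect, one of the two components is common to both descriptions at every $i\in J$.

\item Suppose that $c$ contains a $*$. Then $(U^k,V^k)\in L_w$. Since $p(u^k|w,c)\le p(u^k|w)/p(c|w)$, and likewise for $v^k$, \eqref{light} shows that $L_w$ has probability at most $2k\Delta/(Mp(c|w)^2)$ under $p(u^k|w,c)p(v^k|w,c)$. Thus
\[
I(U^k;V^k|w,c)\ge k\ell-\log(2k\Delta)+2\log p(c|w).
\]
\end{itemize}
Averaging over $(w,c)$ and using $|J|\le k$, we obtain
\begin{align}
I(U^k;V^k|W)&\ge I(U^k;V^k|W,C)-H(C)\nonumber\\
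&\ge H(Z|W,C)+\ell\,\E[\Theta|J|]\nonumber\\
&\qquad-\log(2k\Delta)-3H(C).\label{one}
\end{align}
When $\Theta=0$, the pair $(C,Z)$ specifies one incidence for each $i\in J$. By Lemma~\ref{lem:inc},
\begin{align}
&I(X^k;W)+H(C)+H(Z|W,C)\nonumber\\
&\qquad\ge I(X^k;W,C,Z)\ge\ell\,\E[(1-\Theta)|J|].\label{two}
\end{align}
Adding~\eqref{one} and~\eqref{two} and using $2k\Delta\le(10\Delta)^k$ proves the lemma.
\end{proof}

Now take any pmf in the definition of $\Rr_k(D)$, and write $U^k=\Xh_1^k$ and $V^k=\Xh_2^k$. Let $F$ be the set of times at which all three distortions vanish. Then $H(F)\le k$ and $\E|F|\ge k(1-D_0-D_1-D_2)$.

For $i\in F$, the points $U_i$ and $f_1(\Xh_{0i})$ lie on $X_{1i}$, and the points $V_i$ and $f_2(\Xh_{0i})$ lie on $X_{2i}$. This gives at least two incidences. If $i\in F\setminus J$, then $(U_i,V_i)$ is not an edge. It therefore differs from $\Xh_{0i}$, and there are at least three incidences. Lemma~\ref{lem:inc} with $T=(\Xh_0^k,U^k,V^k,F)$ yields
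\begin{align*}
I(X^k;W,\Xh_0^k,U^k,V^k)&\ge I(X^k;T)-H(F)\\
&\ge\ell\,\E\big[3|F|-|J|\big]-k.
\end{align*}
Adding the bound of Lemma~\ref{lem:main} cancels $\E|J|$, and~\eqref{zb} gives
\[
k(R_1+R_2)\ge3\ell\,\E|F|-5k\log(10\Delta)-k.
\]
This proves Proposition~\ref{prop}(ii) and completes the proof of Theorem~\ref{thm}.

\section{Conclusion}
We showed that the Zhang--Berger region is not the rate--distortion region for two descriptions, and that it and each of its fixed-letter extensions have worst-case loss exactly $3/2$. We have not characterized the rate--distortion region in general, and three narrower questions also remain. Is the Zhang--Berger region optimal for the uniform binary source with Hamming distortion? What is its worst-case factor when the central reproduction is lossless? Our source depends on $k$; is there one finite-alphabet problem for which every $\Rr_k$ is suboptimal?

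\appendices

\section{Proof of Lemma~\ref{lem:graph}}\label{app:graph}
Include each pair in $\Gamma$ independently with probability $1/M$.

Let $A,B$ be as in (P1), with $|A|+|B|=s\ge1$. The number $Y$ of edges in $A\times B$ is binomial with mean $|A||B|/M\le s$. Hence $\E\,2^Y\le e^s$ and $\Prob(Y>\Delta s)\le(e2^{-\Delta})^s$. There are at most $(2N)^s$ such pairs $(A,B)$, and $2eN2^{-\Delta}\le e/16<1/4$. So (P1) fails with probability at most $\sum_{s\ge1}4^{-s}=1/3$.

Any $n$ hyperplanes meet in a projective subspace of dimension at least $m-n=k$, which has at least $M$ points. For a given $x^n$, the edge required in (P2) is thus missing with probability at most $(1-1/M)^{M^2}\le e^{-M}$. So (P2) fails with probability at most $N^{2n}e^{-M}$. This tends to zero as $\ell\to\infty$, because $2n\log N=O(\ell^5)$ and $M=2^{k\ell}$. Both properties therefore hold with positive probability.

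\section{Proof of Lemma~\ref{lem:ternary}}\label{app:ternary}
Suppose that, along a sequence $\eps\to0$, there are pmfs with $\Phi<0$. All statements below are for sufficiently small $\eps$ in this sequence, and all implied constants are absolute. Put $a=\E\,\omega^U$ and $b=\E\,\omega^V$.

{\em Bounds on $a$ and $b$.} By Jensen's inequality, $-\ln\kappa\le5\eps/3$. The terms $\ln3-H(X)$, $I(U;V)$, and the distortions are nonnegative. So $\Phi<0$ forces the pmf of $X$ to tend to the uniform one and both expected distortions to be at most $5/3$. In particular, $\Prob(U-X=2)\le1/60$.

If $X'$ is uniform and $U'-X'\in\{0,1\}$, then every value of $U'$ has probability at most $2/3$. Its pmf is then a mixture of permutations of $(2/3,1/3,0)$, so $|\E\,\omega^{U'}|\le1/\sqrt3$. We can couple $U$ with such a $U'$ so that they differ with probability at most $1/60+o(1)$. The same applies to $V$. Therefore
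\begin{equation}\label{ab}
|a|,|b|\le\frac1{\sqrt3}+\frac{\sqrt3}{60}+o(1)<\frac23.
\end{equation}

{\em A lower bound on $\Phi$.} If $x\ne g(u,v)$, then either $(u-x,v-x)=(1,1)$ or one of these differences is $2$. Checking both cases gives
\[
4d(x,u)+d(x,v)\ge t(u,v)+5\cdot1\{x\ne g(u,v)\}.
\]
Let $\zeta\in\mathbb C$ with $z=|\zeta|\le5\eps/\sqrt3$, and put $h(x)=\re(\bar\zeta\omega^x)$. Any two values of $h$ differ by at most $5\eps$, so
\begin{equation}\label{pointwise}
h(x)+\eps[4d(x,u)+d(x,v)]\ge h(g(u,v))+\eps t(u,v).
\end{equation}
We use the variational inequality $D(P\|Q)\ge\E_P\phi-\ln\E_Qe^{\phi}$ twice. With $Q$ uniform and $\phi=h$, it combines with Hoeffding's lemma to give
\[
\ln3-H(X)\ge\E h(X)-z^2/2.
\]
Let $\E'$ denote expectation under the product of the marginals of $U$ and $V$. With this product as $Q$, it gives
\[
I(U;V)+\E[\eps t+h(g)]\ge-\ln\E'e^{-\eps t-h(g)},
\]
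where $t$ and $g$ are evaluated at $(U,V)$. Together with~\eqref{pointwise}, these yield
\[
\Phi\ge-\ln\E'\big[9p^*(U,V)e^{-h(g)}\big]-z^2/2.
\]

The function $9p^*$ depends only on $u-v$ and equals $1+2\re(\bar r\omega^{u-v})$. Hence $\E'[9p^*]=1+2\re(\bar ra\bar b)$. The function $9p^*\omega^g$ is multiplied by $\omega$ when $1$ is added to both $u$ and $v$, so it is a linear combination of $\omega^u$, $\omega^v$, and $\omega^{-u-v}$. Hence
\[
y:=\E'[9p^*\omega^g]=\alpha_1a+\alpha_2b+\alpha_3\bar a\bar b,
\]
where $\alpha_3=(1+2\omega)/3+O(\eps)$ is the mean of $\omega^{X+U+V}$ under $p^*$. Now use $-\ln\xi\ge1-\xi$, $e^{-h}\le1-h+z^2$, and $9p^*\le3/2$, and give $\zeta$ the phase of $y$. For every $z\in[0,5\eps/\sqrt3]$, we get
\begin{equation}\label{phi}
\Phi\ge z|y|-2z^2-2\re(\bar ra\bar b).
\end{equation}

{\em Choice of $z$.} Write $a\bar b=se^{\mathrm i\theta}$ with $s=|a||b|$ and $|\theta|\le\pi$. Taking $z=0$ in~\eqref{phi} shows that $\re(\bar ra\bar b)>0$, so $s>0$. By~\eqref{coeff}, $|\arg r|<47^\circ$. Hence $|\theta|<137^\circ$ and $\cos(\theta/2)>1/3$.

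The limits of $\alpha_1,\alpha_2,\alpha_3$ all have modulus $1/\sqrt3$, and the first two are equal. Also, $|a+b|\ge(|a|+|b|)\cos(\theta/2)$, by projection onto the bisector of $a$ and $b$. Thus
\begin{align}
\sqrt3\,|y|&\ge(|a|+|b|)\big(\cos\tfrac\theta2-O(\eps)\big)-s\nonumber\\
&\ge2\sqrt s\cos\tfrac\theta2-s-O(\eps\sqrt s).\label{y}
\end{align}
There are two ranges of $s$.
\begin{itemize}
\item Let $s\ge\eps$, and take $z=5\eps/\sqrt3$. By~\eqref{coeff},
\[
2\re(\bar ra\bar b)=\tfrac{\eps s}{3}(5\cos\theta-3\sqrt3\sin\theta)+O(\eps^2).
\]
Substituting this and~\eqref{y} into~\eqref{phi} and using the half-angle formulas gives
\[
\Phi\ge\tfrac{10}{3}\,\eps\sqrt s\,\beta\cos\tfrac\theta2-O(\eps^2),
\]
where $\beta=1-\sqrt s\,\big(\cos\frac\theta2-\frac{3\sqrt3}{5}\sin\frac\theta2\big)$. By~\eqref{ab}, $\beta\ge1-\frac23\cdot\frac{\sqrt{52}}{5}>0.03$. Hence $\Phi\ge\eps^{3/2}/30-O(\eps^2)>0$.

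\item Let $s<\eps$. Then~\eqref{y} gives $|y|\ge\sqrt s/3$, and~\eqref{coeff} gives $2|r|\le3\eps$. The choice $z=10\eps\sqrt s$ is admissible in~\eqref{phi} and yields $\Phi\ge\eps s(1/3-200\eps)>0$.
\end{itemize}
Both cases contradict $\Phi<0$, and the lemma follows.

\end{document}
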